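\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\operatorname{val}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}

\title{Higher Laminations for All Split Groups and Closed Surfaces}
\author{Claude}
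\date{Autonomous unpublished manuscript}

\begin{abstract}
Le described the tropical points of the Fock--Goncharov spaces for $SL_m$ and $PGL_m$, on a surface with boundary, as positive configurations in the affine building. We remove both restrictions: the group may be any split semisimple group, and the surface may be closed. The main step is a tropical cutting and gluing theorem, which proves two conjectures of Le. We deduce that the Hitchin component of a closed surface, for any split group, is the interior of a closed ball on which the mapping class group acts, and whose boundary is the sphere of projective higher laminations.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $S$ be a hyperbolic surface and $G$ a split semisimple group with trivial center. For $S$ closed, Hitchin \cite{H} found a component of the space of representations $\pi_1(S)\to G(\R)$ which is a cell, and which for $G=PGL_2$ is Teichm\"uller space. Thurston showed that Teichm\"uller space is the interior of a closed ball, whose boundary consists of projective measured laminations, and that the mapping class group acts on the whole ball. This paper extends that picture to every $G$.

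When $S$ has boundary, Fock and Goncharov \cite{FG} constructed moduli spaces $\X_{G,S}$ and $\A_{\tilde G,S}$, where $\tilde G$ is the simply connected cover of $G$, with atlases whose transition maps are subtraction-free. They defined higher laminations to be the tropical points of these spaces. Le \cite{Le} gave these points a geometric meaning for $SL_m$ and $PGL_m$: they are positive configurations in the affine building, up to an equivalence defined by cutting and pasting.

Le left two cases open. The first is that of other groups, since his proofs use the determinantal coordinates of type $A$. The second is that of closed surfaces, where no positive atlas is available. There he proposed to define laminations by cutting the surface along a curve. He conjectured that cutting is well defined on tropical points, and that the ways of gluing back are coweights modulo the stabilizer of the length of the curve \cite[\S 6.3]{Le}.

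Several parts of this picture have been developed since. Goncharov and Shen \cite{GS}, building on Kamnitzer's work, related a cone of tropical points to cycles in the affine Grassmannian, for all $G$. The metric geometry of positive configurations in type $A$ is studied in \cite{LO,Le2,M,P2}. Schrader and Shapiro \cite{SS} studied cutting for the quantized function algebras in type $A$, and Sun and Wang \cite{SW} gave coordinates for $SL_3$-webs on closed surfaces. The Hitchin component of a closed surface has compactifications by length spectra \cite{P1} and by the real spectrum \cite{BIPP}. An equivariant closed ball was obtained for $PSL_2(\R)\times PSL_2(\R)$ by Martone, Ouyang and Tamburelli \cite{MOT}. We know of no earlier one for a simple group of rank at least two.

Our main result is the following. Here $H$ is the Cartan subgroup and $W$ the Weyl group of $G$.

\begin{theorem}\label{main}
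Let $G$ be any split semisimple group with trivial center.
\begin{enumerate}
\item If $S$ has boundary, the points of $\X_{G,S}(\R^t)$ correspond bijectively to $\pi_1(S)$-equivariant positive configurations of chambers at infinity of the affine building, up to isometry. The same holds for $\A_{\tilde G,S}(\R^t)$ and configurations of horospheres.

\item The definition of $\X$-laminations extends to closed surfaces. For any $S$, let $S'$ be obtained by cutting along a simple closed curve $\gamma$ that is not homotopic to a point or to a boundary component. Then laminations restrict from $S$ to $S'$. The image consists of the laminations whose lengths along the two new boundary components are $\ell$ and $-w_0\ell$ with $\ell$ dominant. For laminations with coefficients in $\bA=\Z,\Q$ or $\R$, the fiber is $H(\bA^t)/W_\ell$, where $W_\ell\subset W$ is the stabilizer of $\ell$.

\item If $S$ is closed, the space of laminations is a piecewise-linear cone homeomorphic to $\R^D$, where $D=-\chi(S)\dim G$. Its projectivization compactifies the Hitchin component to a closed ball of dimension $D$. The action of the mapping class group extends to an action by homeomorphisms of this ball, and is piecewise-linear on laminations.
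\end{enumerate}
\end{theorem}

Part (1) is a short consequence of the theory of total positivity. The idea of reading tropical minors off the building goes back to \cite{K,GS,Le}. Part (2) contains both of Le's conjectures, and most of the work lies in (2) and (3).

The difficulty is the following. If the holonomy $h$ of $\gamma$ has a singular tropical length, the quantities $\alpha_i(h)-1$ can have arbitrary valuations. They measure the width of a collar around $\gamma$. These valuations affect the lamination, but the lamination does not determine them. We show that they combine with the twist parameter into a single Cartan projection in a Levi subgroup, and that this projection is exactly what the lamination records.

Section 2 states the facts we use about positivity, and Section 3 tropicalizes them. Section 4 proves part (1). Section 5 defines laminations on all surfaces, proves part (2), and constructs global coordinates. Section 6 proves part (3). Section 7 compares our construction with Le's proposal and with the compactifications of Parreau and Thurston.

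\section{Background}

\subsection{Setup}

Let $S$ be a compact oriented surface, possibly with marked points on its boundary. We fix a hyperbolic structure in which the marked points and the unmarked boundary components are cusps. The lifts of the cusps form a cyclic set $C$ on the circle at infinity, which is empty exactly when $S$ is closed. Let $\Omega$ be the union of $C$ with the attracting and repelling fixed points $\delta^\pm$ of the hyperbolic elements $\delta\in\pi_1(S)$. If $C\neq\emptyset$, then $C$ meets both open arcs bounded by $\delta^\pm$.

Let $G$ have rank $r$ and $N$ positive roots. Fix opposite Borel subgroups $B^\pm=HU^\pm$, with $U=U^+$, and root subgroups $x_i(s)=\exp(se_i)$ and $y_i(s)=\exp(sf_i)$. Write $\alpha_i$ for the simple roots, $\omega_i$ for the fundamental weights, and $h^\beta$ for the value of a character $\beta$ at $h\in H$. The space $H(\bA^t)$ is the coweight lattice tensored with $\bA$, and $\fa=H(\R^t)$. The additive characters $\chi_i$ of $U$ and $\chi_i^-$ of $U^-$ are given by $\chi_i(x_j(s))=\chi_i^-(y_j(s))=\delta_{ij}s$.

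Let $\eps\in H$ satisfy $\alpha_i(\eps)=-1$ for all $i$, and put $g^\iota=\eps g^{-1}\eps$. The anti-automorphism $\iota$ fixes $x_i(s)$ and $y_i(s)$.

We work over the field $\cK=\R((t^\R))$ of Hahn series, with valuation ring $\cO$. It contains $\R((t))$ and is real closed. By the Tarski--Seidenberg principle, the semialgebraic statements recalled below hold over $\cK$ as well as over $\R$.

\subsection{Total positivity}

Let $U_{\geq0}$ and $U^-_{\geq0}$ be the monoids generated by the $x_i(s)$, respectively the $y_i(s)$, with $s>0$. Together with $H_{>0}$ they generate $G_{\geq 0}$, which lifts canonically to $\tilde G$. The products along a reduced word for $w_0$ form $U^\pm_{>0}$. We call the arguments in such a product its \emph{parameters}. An element $u\in U_{>0}$ is \emph{normalized} if $\chi_i(u)=1$ for all $i$. Put
\[
H_{>1}=\{h\in H_{>0}:\alpha_i(h)>1\text{ for all }i\}.
\]
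For a set $I$ of simple roots, with Levi subgroup $L$ and Weyl group $W_I$, let $L_{>0}=U^-_{L,>0}H_{>0}U_{L,>0}$. This set is stable under multiplication on either side by the corresponding monoid $L_{\geq 0}$.

\smallskip
\noindent\textbf{(P1)} \cite{Lu} For each $i$ there is a representation $V_i$ of $\tilde G$ whose weights lie in the convex hull of $W\omega_i$, with $\omega_i$ of multiplicity one, and with a basis of weight vectors in which all $e_j$ and $f_j$ have nonnegative matrices. Let $V_i^I$ be spanned by the basis vectors whose weights differ from $\omega_i$ by a sum of roots in $I$. Then $L_{>0}$ acts on $V_i^I$ with strictly positive entries.

In simply laced type, take the fundamental representation with its canonical basis. In the other types, restrict a fundamental representation of the simply laced group from which $\tilde G$ is obtained by folding. The entries between extremal weight vectors are the generalized minors $\Delta_{v\omega_i,w\omega_i}$.

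\smallskip
\noindent\textbf{(P2)} \cite{BZ,FZ} The parameters of an element of $U_{>0}$ are subtraction-free expressions in its minors $\Delta_{\omega_i,w\omega_i}$, and similarly for $U^-_{>0}$. The parameters of an element of $L_{>0}$, including its factor in $H_{>0}$, are subtraction-free expressions in its minors $\Delta_{v\omega_i,w\omega_i}$ with $v,w\in W_I$. The equation $uB^-=yB^+$ defines a bijection $U_{>0}\to U_{>0}^-$ which is subtraction-free in both directions.

\subsection{Relation to configurations of flags}

For a tuple $\bp=(p_0,\dots,p_j)$ of elements of $U_{>0}$, put
\[
F(\bp)=(p_0B^-,\ p_0p_1B^-,\ \dots,\ p_0\cdots p_jB^-).
\]
We place the flags of a cyclic configuration at the vertices of a polygon, and call any side or diagonal a \emph{chord}. A \emph{frame} for the oriented chord $(F,F')$ is an element $\phi\in G$ with $\phi(B^-,B^+)=(F,F')$. It is \emph{pinned} by a third flag $F''$ if $F''=\phi uB^-$ with $\chi_i(u)=1$ for all $i$.

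\smallskip
\noindent\textbf{(P3)} \cite[\S\S5--6]{FG} Each chord of a finite positive configuration has a frame in which the flags on its two sides, listed from $B^-$ to $B^+$, are $F(\bp)$ and $\eps F(\bp')$. Conversely, every such configuration is positive. The frame is unique up to $H_{>0}$ and up to $\eps$, which exchanges the sides. The parameters of $(\bp,\bp')$ modulo $H$ form a chart of the positive atlas. Passing to a subconfiguration is a positive map.

In particular, each third flag pins exactly one frame.

\smallskip
\noindent\textbf{(P4)} \cite[\S\S6--7]{FG} A point $x\in\X_{G,S}(\R_{>0})$ with holonomy $\rho$ determines an equivariant map $\xi_x:\Omega\to G/B^+$ which is positive on every finite subset. For hyperbolic $\delta$, the element $\rho(\delta)$ is conjugate into $H_{>1}$, and $\xi_x(\delta^+)$ is its attracting flag. For $S$ closed the same holds, with $\X_{G,S}(\R_{>0})$ the Hitchin component.

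For closed $S$ we define $\X_{G,S}(\cK_{>0})$ as the set of conjugacy classes of $\cK$-points of the semialgebraic set of Hitchin representations.

\subsection{Cutting along a curve}\label{cutting}

Throughout, $\gamma$ is a simple closed geodesic not homotopic to a boundary component, and $S'$ is the cut surface. Its new boundary components $\gamma_\pm$ carry the boundary orientation. A point of $\X_{G,S'}$ has monodromies $h_\pm\in B^+/U=H$ along $\gamma_\pm$. Let $\X_{G,S'}(\gamma)$ be the locus where $h_+\in H_{>1}$ and $h_-=w_0(h_+^{-1})$.

\smallskip
\noindent\textbf{(P5)} \cite[Theorem 7.6]{FG} Restricting to $S'$ and framing $\gamma_\pm$ by their attracting flags gives a principal $H_{>0}$-bundle
\[
\X_{G,S}(\R_{>0})\to\X_{G,S'}(\gamma)(\R_{>0}),\qquad x\mapsto x|_{S'}.
\]
The group $H_{>0}$ acts by changing the gluing.

The lifts of $\gamma$ cut the universal cover into \emph{regions}. The \emph{vertices} of a region are its cusps, together with the attracting endpoint, for the boundary orientation, of each lift bounding it. Thus each endpoint of a lift is a vertex of exactly one region. The point $x|_{S'}$ is given by restricting $\xi_x$ to the vertices of each region.

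\begin{lemma}\label{monomial}
In a suitable positive chart of $\X_{G,S'}$, the map $(h_+,h_-)$ is monomial. On positive real points it is onto $H_{>0}\times H_{>0}$.
\end{lemma}

\begin{proof}
Fix an ideal triangulation. Write the flags of each triangle as $(B^-,uB^-,B^+)$, using $H$ to set $r$ parameters of $u$ equal to $1$. Lift them to the principal flags $U^-$, $uU^-$, $\bar w_0U^-$. Up to sign, the $H$-valued invariants of the three pairs are trivial or are given by the minors $\Delta_{\omega_i,w_0\omega_i}(u)$, which are monomials in the parameters \cite{BZ}. For each interior edge, take as coordinate the ratio of the two lifts at one of its ends. This gives a positive chart, as in \cite[\S6]{FG}. The ratio at the other end is then a monomial, and $h_\pm$ is the product of the ratios around a puncture.

In logarithmic coordinates the map is linear, so it suffices to find one point where it is a submersion. Take a Fuchsian point with hyperbolic boundary holonomies, composed with the principal embedding. There
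\[
H^2(S',\partial S';\mathfrak g)\cong H^0(S';\mathfrak g)^*=0,
\]
so $H^1(S';\mathfrak g)\to H^1(\partial S';\mathfrak g)$ is onto. The fundamental groups are free, so all these deformations integrate. The framings deform with them, and positivity is an open condition.
\end{proof}

\section{Tropical points}

For $s\in\cK$ write $[s]=-\val s$. For $h\in H(\cK)$ define $[h]\in\fa$ by $\beta([h])=[h^\beta]$. For $s,s'\geq0$ we write $s\lesssim s'$ if $[s]\leq[s']$, and $s\asymp s'$ if $[s]=[s']$. Since $[s+s']=\max([s],[s'])$, subtraction-free expressions respect $\asymp$.

We apply these symbols to nonnegative matrices entry by entry. For $g,g'\in G_{\geq0}$, the relation $g\asymp g'$ refers to the matrices in all the $V_i$. It is compatible with products. By (P2), for elements of $U^\pm_{>0}$ or $L_{>0}$ it means that corresponding parameters have equal valuations. In particular $\iota$ preserves it on $U_{>0}$.

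Applying $[\,\cdot\,]$ to coordinates maps the $\cK_{>0}$-points of a positive space onto its $\R^t$-points. We write $x\asymp\tilde x$ when two points have the same image. By (P3), two finite positive configurations have the same tropical point if and only if $(\bp,\bp')\asymp(\tilde\bp,\tilde\bp')$ in suitable frames for one chord, or equivalently for every chord. We may take the frames pinned by any third vertex, because $\chi_i(p_0\cdots p_j)$ is a sum of parameters. If $S$ has boundary, then $x\asymp\tilde x$ if and only if $\xi_x(T)\asymp\xi_{\tilde x}(T)$ for all finite $T\subset C$.

\begin{lemma}\label{overlap}
Let a diagonal cut a positive configuration $P$ into polygons $P_1$ and $P_2$. Let $c$ be a vertex of $P_2$ not on the diagonal. Then the tropical points of $P_1\cup\{c\}$ and $P_2$ determine that of $P$.
\end{lemma}

\begin{proof}
Use the frame for the diagonal pinned by $c$. The first tropical point determines the valuations of the parameters on one side, and the second determines those on the other.
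\end{proof}

\begin{lemma}\label{commute}
The rule $F(g\cdot\bp)=gF(\bp)$ defines an action of $G_{\geq0}$ on tuples, which is subtraction-free in the parameters of $g$ and $\bp$. If $y\in U^-_{\geq0}$ and $\chi_i^-(y)\,\chi_i(p_0\cdots p_j)\lesssim1$ for all $i$, then $y\cdot\bp\asymp\bp$.
\end{lemma}

\begin{proof}
An element of $U_{\geq0}$ multiplies $p_0$ on the left, and $H_{>0}$ acts by conjugation. The element $y_i(s)$ commutes with $x_{i'}(s')$ for $i'\neq i$, and
\[
y_i(s)x_i(s')=x_i\Big(\frac{s'}{1+ss'}\Big)\,\alpha_i^\vee\Big(\frac1{1+ss'}\Big)\,y_i\Big(\frac{s}{1+ss'}\Big).
\]
We can therefore move it to the right until it is absorbed by $B^-$. Under the stated hypothesis, every factor $1+ss'$ that arises is $\asymp1$.
\end{proof}

\section{Laminations on a surface with boundary}

\subsection{The affine building}

Since the value group of $\cK$ is $\R$, the affine building of $G$ is the set $G(\cK)/G(\cO)$ \cite{BT}. Let $o$ be its base point. It has an invariant distance $d$ with values in the dominant cone of $\fa$, determined by $d(o,t^{-\lambda}o)=\lambda$ for dominant $\lambda$. The group $\tilde G(\cO)$ preserves the $\cO$-span of the basis of $V_i$. So the Cartan decomposition gives, for $g\in\tilde G(\cK)$,
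\begin{equation}\label{distance}
\omega_i\big(d(t^{-\lambda}o,\;g\,t^{-\mu}o)\big)=\max_{v,v'}\big([g_{vv'}]-\wt(v)(\lambda)+\wt(v')(\mu)\big),
\end{equation}
where $v,v'$ run over the basis of $V_i$.

A flag over $\cK$ is a chamber at infinity of the building. A chord with frame $\phi$ spans the apartment $\{\phi t^{-\lambda}o:\lambda\in\fa\}$. A map between two apartments \emph{matches} the frames $\phi$ and $\tilde\phi$ if it sends $\phi t^{-\lambda}o$ to $\tilde\phi t^{-\lambda}o$ for all $\lambda$.

\subsection{Laminations on a disc}

\begin{definition}
Consider two positive configurations indexed by the same cyclic set. An \emph{isometry} $f$ between them consists of one map for each chord, between the corresponding apartments, matching some pair of frames. We require $d(f(p),f(q))=d(p,q)$ whenever $p$ and $q$ lie in the apartments of chords that do not cross.
\end{definition}

\begin{theorem}\label{disc}
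Two finite positive configurations of at least three flags are isometric if and only if they have the same tropical point. The isometry is then unique, and it matches all corresponding pinned frames.
\end{theorem}

\begin{proof}
Suppose the tropical points agree. For each chord, let $f$ match frames in which $(\bp,\bp')\asymp(\tilde\bp,\tilde\bp')$. By Section 3, it matches all pinned frames. Reversing the chord replaces $u\in U_{>0}$ by the element $y$ with $uB^-=yB^+$, so by (P2) it gives the same map.

Take two distinct chords that do not cross. Work in such a frame for the first, with the second on the side of $\bp$. There are two cases, in which $P$ and $Q$ denote products of consecutive $p_j$.
\begin{itemize}
\item The second chord is $(PB^-,B^+)$. It has the frame $g=P$, in which the flag $B^-$ becomes $\eps P^\iota B^-$.
\item The second chord is $(PB^-,PQB^-)$, where $P$ may be $1$. Write $QB^-=yB^+$. The chord has the frame $g=Py$, in which the flag $B^+$ becomes $\eps y^\iota B^+$.
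\end{itemize}
In both cases (P2) gives $g\asymp\tilde g$, and the position of the third flag shows that $f$ matches $g$ and $\tilde g$. By \eqref{distance}, $f$ preserves distances.

Conversely, let $f$ be an isometry. Choose frames for a side of the polygon that are matched by $f$, and in which the configurations are $(B^-,F(\bp),B^+)$ and $(B^-,F(\tilde\bp),B^+)$. Put $P_j=p_0\cdots p_j$ and $P_{-1}=1$. For $\lambda$ deep in the dominant cone, $P_jt^{-\lambda}o=t^{-\lambda}o=\tilde P_jt^{-\lambda}o$. Since $f$ preserves distance zero, it matches $P_j$ and $\tilde P_j$.

Hence the right side of \eqref{distance} is the same function of $(\lambda,\mu)$ for $g=p_j$ and for $g=\tilde p_j$. Taking $-\lambda$ deep in the dominant cone selects the row of weight $\omega_i$. Then taking $\mu$ deep in the $w$-translate of the dominant cone selects $[\Delta_{\omega_i,w\omega_i}(g)]$. By (P2), $p_j\asymp\tilde p_j$. So the tropical points agree, and $f$ matches the pinned frames of this side. Applying this to subpolygons proves the same for every chord, which gives uniqueness.
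\end{proof}

\begin{rmk}
Crossing chords must be excluded. For $PGL_3$, four real flags tangent to a conic have tropical point $0$. The first and third tangents meet on the line through the second and fourth points only when the four points are harmonic. A distance between the two diagonal apartments detects this incidence.
\end{rmk}

\subsection{The $\X$-space and $\A$-space of a general surface}

A principal flag $gU$ determines the horosphere $gU(\cK)o$. It meets the apartment of each chord ending at $gB^+$ in one point. An isometry of configurations of horospheres is an isometry of the underlying configurations of flags that preserves these points. Chambers and horospheres take the place of Le's cones and virtual points.

\begin{theorem}\label{open}
Let $S$ have boundary. Two points of $\X_{G,S}(\cK_{>0})$ have the same tropical point if and only if their configurations of chambers indexed by $C$ are isometric. The same holds for $\A_{\tilde G,S}(\cK_{>0})$ and horospheres. The isometry is unique and equivariant.
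\end{theorem}

\begin{proof}
For $\X$, apply Theorem~\ref{disc} to the finite subsets of $C$. By uniqueness, the isometries are compatible and equivariant.

For $\A$ it again suffices to treat a polygon. Put one principal flag at $U$ and an adjacent flag at $B^-$. A positive chart consists of the parameters of $\bp$, no longer taken modulo $H$, and the $H$-valued invariants of the chords at the chosen vertex. Changing the vertex is a positive map (\cite[\S8]{FG}, \cite{GS}).

If the tropical points agree, the isometry of Theorem~\ref{disc} matches the frames $P_j$ and $\tilde P_j$ of this chart. So it preserves the points on the horosphere of the chosen vertex, which was arbitrary. Conversely, if $f$ preserves all these points, the proof of Theorem~\ref{disc} gives $\bp\asymp\tilde\bp$. The valuation of the invariant of a chord is the vector between the two distinguished points of its apartment, so it is preserved too.
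\end{proof}

This proves Theorem~\ref{main}(1). The integral points are the isometry classes that have a representative over $\R((t))$.

\section{Laminations on a closed surface}

\subsection{Outline}

We first show that an attracting flag has a well-defined tropical position when it is seen from only one side of its axis. This leads to a definition of laminations on any surface. We then compute the tropical points of an annulus in terms of lengths and twists. The annulus controls every gluing, and it also supplies the coordinates that a closed surface lacks. Until Section~\ref{coordinates}, $S$ may be closed or have boundary.

\subsection{One-sided configurations}

Let $k$ be the largest height of a difference of two weights of one of the $V_i$. For normalized $u\in U_{>0}$ and $h\in H_{>1}$, put
\[
u_j=h^juh^{-j},\qquad m=u_{-k}\cdots u_{-2}u_{-1}.
\]
The parameters of $u$ are at most $1$, so $m\in U(\cO)$.

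In each $V_i$ write $u=1+\sum_{\beta\ne0}u^{(\beta)}$, where $u^{(\beta)}$ raises weights by $\beta$. For a sequence $\bb=(\beta_1,\dots,\beta_l)$ of nonzero sums of simple roots, put
\[
u^{\bb}=u^{(\beta_1)}\cdots u^{(\beta_l)},\qquad \sigma_q=\beta_1+\dots+\beta_q .
\]
The empty sequence is allowed. The matrix $u^{\bb}$ is nonnegative, and it vanishes if $l>k$.

\begin{lemma}\label{absorb}
We have
\begin{equation}\label{mformula}
m\asymp\sum_{\bb}\frac{u^{\bb}}{h^{\sigma_1}\cdots h^{\sigma_l}},
\end{equation}
and $x_i(\alpha_i(h)^{-k})\,m\asymp m$ for every $i$.
\end{lemma}

\begin{proof}
Expanding the product, $m$ is the sum of the terms $h^{j_1\beta_1+\dots+j_l\beta_l}u^{\bb}$ with $-k\leq j_1<\dots<j_l\leq-1$. Every $\bb$ with $u^{\bb}\neq0$ occurs. Since $h^{\beta_q}>1$, the largest term for a given $\bb$ has $j_q=q-l-1$. This gives \eqref{mformula}. The same expansion gives the same answer for $u_{-k}m$. Finally, $1\leq x_i(\alpha_i(h)^{-k})\leq u_{-k}$ entrywise, as one sees by deleting the other factors of $u_{-k}$.
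\end{proof}

\begin{prop}\label{replace}
Let $\delta$ be hyperbolic. Let $T\subset\Omega$ be a finite set of at least two points in one open arc from $\delta^-$ to $\delta^+$, and let $c$ be its last point. Let $c'\in\Omega$ lie in the same arc, at or beyond $\delta^kc$. Then for every $x\in\X_{G,S}(\cK_{>0})$,
\[
\xi_x(T\cup\{c'\})\asymp\xi_x(T\cup\{\delta^+\}).
\]
\end{prop}

\begin{proof}
Use the frame for $(c,\delta^+)$ pinned by $\delta c$. Then $\rho(\delta)=uh$ with $u$ normalized and $h\in H_{>1}$. For $j>0$,
\[
\xi_x(\delta^jc)=u_0\cdots u_{j-1}B^-,\qquad \xi_x(\delta^{-j}c)=\eps(u_{-j}\cdots u_{-1})^\iota B^- .
\]
By (P3), the flags of $T\setminus\{c\}$ are $\eps F(\bp)$ for some $\bp$. These points lie between $\delta^{-j}c$ and $c$ for some $j$. So $\chi_i$ of the product of the members of $\bp$ is at most $\chi_i(u_{-j}\cdots u_{-1})\lesssim1$.

Also by (P3), $\xi_x(c')=zB^-$ with $z\in u_0\cdots u_{k-1}U_{\geq0}$. Conjugating Lemma~\ref{absorb} by $h^k$ gives $x_i(1)z\asymp z$. Write $zB^-=yB^+$ with $y\in U^-_{>0}$. In $V_i$, the column of $z$ of lowest weight is proportional to the column of $y$ of highest weight. Hence
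\[
1+\chi_i^-(y)\leq\Delta_{\omega_i,\omega_i}(x_i(1)y)=\frac{\Delta_{\omega_i,w_0\omega_i}(x_i(1)z)}{\Delta_{\omega_i,w_0\omega_i}(z)}\asymp1 .
\]
So $\chi_i^-(y)\lesssim1$ for all $i$, and in particular $y\in G(\cO)$.

The element $y^{-1}$ carries $\xi_x(T\cup\{c'\})$ to the configuration formed by $\eps F(y^\iota\cdot\bp)$, $B^-$ and $B^+$. By Lemma~\ref{commute}, $y^\iota\cdot\bp\asymp\bp$.
\end{proof}

\subsection{Main definitions}

\begin{definition}\label{def}
A finite set $T\subset\Omega$ of at least three points is \emph{one-sided} if, whenever $\delta^+\in T$, all the other points of $T$ lie in a single open arc bounded by $\delta^\pm$.

Two points $x,\tilde x\in\X_{G,S}(\cK_{>0})$ are \emph{equivalent} if $\xi_x(T)$ and $\xi_{\tilde x}(T)$ are isometric for every one-sided $T$. A \emph{lamination} is an equivalence class. It has \emph{coefficients in} $\bA$ if the tropical coordinates of all these configurations lie in $\bA$.
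\end{definition}

By Theorem~\ref{disc}, equivalence means that $\xi_x(T)\asymp\xi_{\tilde x}(T)$ for all one-sided $T$. The definition involves no choices, so the mapping class group acts on laminations. The automorphisms $t\mapsto t^s$ of $\cK$, for real $s>0$, act on laminations by scaling.

\begin{cor}\label{conj1}
If $S$ has boundary, then $x$ and $\tilde x$ are equivalent if and only if $x\asymp\tilde x$. For any $S$, equivalent points satisfy $x|_{S'}\asymp\tilde x|_{S'}$.
\end{cor}

\begin{proof}
Finite subsets of $C$ are one-sided. Conversely, let $T$ be one-sided and $\delta^+\in T$. Choose $c_0\in C$ in the arc containing the other points, and replace $\delta^+$ by $\delta^jc_0$ with $j$ large. The set remains one-sided. By Proposition~\ref{replace}, its tropical point is unchanged for every $x$. After finitely many such steps, $T\subset C$.

The last assertion holds because finite sets of vertices of a region are one-sided.
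\end{proof}

This proves Le's first conjecture, that cutting respects valuations. The attracting flags are taken over $\cK$, since they need not be defined over $\R((t))$.

\subsection{The annulus}

Let $A$ be the annulus with one marked point on each boundary circle. Then $\pi_1(A)=\langle\delta\rangle$, and $C$ consists of the orbits of two points $a$ and $b$ on opposite sides of the axis. A triangulation has two triangles and two interior edges, so $\dim\X_{G,A}=2(N-r)+2r=2N$.

For $u\in U$ and $h\in H_{>1}$, there is a unique $n=n(u,h)\in U$ with $hnh^{-1}=nu$. Solving for it weight by weight gives
\begin{equation}\label{nformula}
n(u,h)=\sum_{\bb}\frac{u^{\bb}}{(h^{\sigma_1}-1)\cdots(h^{\sigma_l}-1)} .
\end{equation}
Over $\R$ it is the convergent product $\cdots u_{-2}u_{-1}$. So it lies in $U_{\geq0}$ or $U_{>0}$ whenever $u$ does, and the same then holds over $\cK$.

The positive points of $\X_{G,A}$ correspond bijectively to quadruples $(u,u',h,\tau)$ with $u,u'$ normalized, $h\in H_{>1}$ and $\tau\in H_{>0}$. The correspondence is
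\begin{equation}\label{annulusdata}
\rho(\delta)=h,\qquad \xi(a)=\tau nB^-,\qquad \xi(b)=\eps n'B^-,
\end{equation}
where $n=n(u,h)$ and $n'=n(u',h)$. Indeed, these formulas give $\xi(\delta^ja)=\tau nu_0\cdots u_{j-1}B^-$ for $j\ge 0$, and similarly for $b$, so the configuration is positive by (P3). Conversely, by (P3) and (P4) a positive point has this form in exactly one frame for $(\delta^-,\delta^+)$. The element $\tau n$ is the frame for $(a,\delta^+)$ pinned by $\delta a$, and $\eps n'$ is the frame for $(b,\delta^+)$ pinned by $\delta b$.

The \emph{length} is the dominant vector $\ell=[h]$. Let $I=\{i:\alpha_i(\ell)=0\}$, with Levi subgroup $L$ and Weyl group $W_\ell$. Put
\[
u_I=\prod_{i\in I}x_i(1),\qquad n_I=n(u_I,h),\qquad g=n_I^\iota\,\tau\,n_I\in L_{\geq0},
\]
where the product is taken in a fixed order.

\begin{definition}
The \emph{twist} $\kappa=\kappa(h,\tau)\in\fa/W_\ell$ is defined by $g\in L(\cO)\,t^{-\kappa}L(\cO)$.
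\end{definition}

We use the representative with $\alpha_i(\kappa)\geq0$ for $i\in I$. Then $\omega_i(\kappa)$ is the largest value of $[\,\cdot\,]$ on the entries of $g$ in $V_i^I$. It is important that $\kappa$ does not depend on $u$ or $u'$. If $\alpha_i(h)-1\asymp1$ for all $i\in I$, then $n_I\in L(\cO)$ by \eqref{nformula}, and $\kappa$ is the orbit of $[\tau]$.

\begin{theorem}\label{annulus}
Two points of $\X_{G,A}(\cK_{>0})$ have the same tropical point if and only if $u\asymp\tilde u$, $u'\asymp\tilde u'$, $\ell=\tilde\ell$ and $\kappa=\tilde\kappa$.
\end{theorem}

\begin{proof}
Let $m'$ be formed from $u'$ as $m$ is from $u$.

\smallskip
\emph{Step 1: $n\asymp n_Im$ and $n'\asymp n_Im'$.}
If $\sigma\neq0$ is a sum of simple roots in $I$, then $h^\sigma\asymp1$ and $0<h^\sigma-1\lesssim1$. For any other nonzero sum of simple roots, $h^\sigma-1\asymp h^\sigma$. Call $\bb$ \emph{internal} if all its members are sums of roots in $I$.

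Each $u^{(\beta)}$ is a combination of words in the $e_i$ with nonnegative coefficients $\lesssim1$, and $u^{(\alpha_i)}=e_i$. Splitting the members of an internal sequence into simple roots only adds denominators $\lesssim1$ in \eqref{nformula}. So the internal part of \eqref{nformula} is $\asymp$ its subsum over sequences of simple roots in $I$. This subsum is the same for $u$ and for $u_I$. Hence the internal part is $\asymp n_I$.

Now multiply the internal part by the right side of \eqref{mformula}. The term indexed by an internal $\bb'$ and an arbitrary $\bb''$ is $\lesssim$ the term of \eqref{nformula} indexed by their concatenation. The two terms are $\asymp$ if $\bb'$ is the longest internal initial segment of the concatenation. Every sequence has such a decomposition, so $n\asymp n_Im$. The same argument applies to $n'$.

\smallskip
\emph{Step 2: the four invariants determine the tropical point.}
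For $g_0\in G_{\geq0}$, let $\Pi(\bp',g_0,\bp)$ be the configuration formed by $\eps F(\bp')$ and $g_0F(\bp)$. Translating by $g_1^{-1}$ shows that
\[
\Pi(\bp',g_1g_0g_2,\bp)=\Pi(g_1^\iota\cdot\bp',\,g_0,\,g_2\cdot\bp).
\]
By (P3) and Lemma~\ref{commute}, the tropical point of $\Pi(\bp',g_0,\bp)$ depends only on the valuations of the parameters of its three arguments.

The coordinates on $\X_{G,A}$ are positive functions of the six flags at $a$, $\delta a$, $\delta^2a$, $b$, $\delta b$, $\delta^2b$. These flags form $\Pi((n',u_0',u_1'),\tau,(n,u_0,u_1))$. By Step 1, this has the same tropical point as
\[
\Pi(\bp',g,\bp),\qquad \bp=(m,u_0,u_1),\quad \bp'=(m',u_0',u_1').
\]

Let $i\in I$. Lemma~\ref{absorb} gives $x_i(1)\cdot\bp\asymp\bp$. Since $\chi_i(mu_0u_1)\asymp1$, Lemma~\ref{commute} gives $y_i(1)\cdot\bp\asymp\bp$. The same holds for $\bp'$. Let $E\in L_{>0}$ be a product of elements $x_i(1)$ and $y_i(1)$ with $i\in I$. Then $E\cdot\bp\asymp\bp$ and $E^\iota\cdot\bp'\asymp\bp'$, so
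\[
\Pi(\bp',g,\bp)\asymp\Pi(\bp',EgE,\bp).
\]
By (P1), $E$ has strictly positive real entries on $V_i^I$. So $[\,\cdot\,]$ takes the value $\omega_i(\kappa)$ on every entry of $EgE$ in $V_i^I$. Since $EgE\in L_{>0}$, (P2) shows that $\kappa$ determines the valuations of its parameters. Those of $\bp$ and $\bp'$ are determined by $\ell$ and the valuations of the parameters of $u$ and $u'$.

\smallskip
\emph{Step 3: the tropical point determines the four invariants.}
The set $\{a,\delta a,\delta^2a,\delta^+\}$ is one-sided. In the pinned frame $\tau n$, its configuration is given by the tuple $(u,huh^{-1})$. By Corollary~\ref{conj1}, the tropical point therefore determines $\ell$, and $u$ up to $\asymp$. The same holds for $u'$.

Put $o_a=\tau no$ and $o_b=\eps n'o$. Apply the proof of Proposition~\ref{replace} to $T=\{\delta^{-1}a,a\}$ and $c'=\delta^ka$. It gives a frame $\tau ny$ for the chord $(a,\delta^ka)$, with $y\in G(\cO)$. In this frame the flag at $\delta^{-1}a$ is $\eps pB^-$, with $\chi_i(p)\asymp\alpha_i(h)^{-1}$. It follows that
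\[
o_a=\tau nyo=\phi\,t^{-\ell}o,
\]
where $\phi$ is the frame for $(a,\delta^ka)$ pinned by $\delta^{-1}a$. The points $h^jo_a$ and $o_b$ have the same description, using the chords $(\delta^ja,\delta^{j+k}a)$ and $(b,\delta^kb)$. These chords do not cross. By Theorem~\ref{disc}, the tropical point determines $d(o_b,h^jo_a)$ for every $j$.

This distance is $d(o,(n')^\iota h^j\tau n\,o)$. We have $h\asymp t^{-\ell}$, and $t^{-\ell}$ is central in $L$. So Step 1 gives
\[
(n')^\iota h^j\tau n\asymp (m')^\iota\,t^{-j\ell}g\,m .
\]
As $m,m'\in G(\cO)$, the distance equals $d(o,t^{-j\ell}go)$. The element $g$ preserves the eigenspaces of $\ell$ on $V_i$, and the top eigenspace is $V_i^I$. By \eqref{distance},
\begin{equation}\label{twist}
d(o_b,h^jo_a)=\kappa+j\ell\qquad\text{for all large }j .
\end{equation}
Hence $\kappa$ is determined as well.
\end{proof}

\subsection{Cutting and gluing}

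We return to the setting of Section~\ref{cutting}. Fix a lift of $\gamma$, with stabilizer generated by an element $\delta$ representing $\gamma_+$. Choose vertices $a$ and $b$ of the two adjacent regions, different from $\delta^\pm$. Restricting $\xi_x$ to their orbits under $\delta$ gives a positive point $x_A$ of $\X_{G,A}$, with data $(u,u',h,\tau)$.

The elements $u$, $u'$ and $h=h_+$ depend only on $x|_{S'}$, and changing the gluing translates $\tau$. By (P5), the map
\begin{equation}\label{FN}
x\longmapsto(x|_{S'},\tau)\in\X_{G,S'}(\gamma)\times H_{>0}
\end{equation}
is a semialgebraic homeomorphism on positive real points. It is therefore a bijection on $\cK_{>0}$-points. Write $\kappa(x)=\kappa(h,\tau)$.

\begin{theorem}\label{gluing}
Two points $x,\tilde x\in\X_{G,S}(\cK_{>0})$ are equivalent if and only if $x|_{S'}\asymp\tilde x|_{S'}$ and $\kappa(x)=\kappa(\tilde x)$.
\end{theorem}

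\begin{proof}
Finite subsets of the union of the orbits of $a$ and $b$ are one-sided. So equivalent points have $x_A\asymp\tilde x_A$. Necessity now follows from Corollary~\ref{conj1} and Theorem~\ref{annulus}.

Conversely, assume the two conditions. The orbit of $a$ consists of vertices of one region. So Proposition~\ref{replace}, applied to $\{a,\delta a,\delta^2a\}$, gives $u\asymp\tilde u$ and $\ell=\tilde\ell$. Likewise $u'\asymp\tilde u'$. By Theorem~\ref{annulus}, $x_A\asymp\tilde x_A$.

Call a finite set of vertices of regions \emph{admissible} if, whenever one of its points $c$ is an endpoint of a lift, all the other points lie strictly on the side of that lift which contains the region of $c$.

We first reduce from one-sided sets to admissible sets. If $C\ne\emptyset$, this was done in Corollary~\ref{conj1}. If $S$ is closed, every open arc contains both endpoints of some lift of $\gamma$. Given a point of a one-sided set, take a lift with both endpoints in a very short arc next to that point, on the side of its axis containing the other points. Replace the point by the endpoint of this lift whose region faces the other points. By Proposition~\ref{replace}, the tropical point is unchanged for every $x$. Doing this for each point in turn, with arcs short enough to preserve the earlier conditions, produces an admissible set.

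Now let $T$ be admissible. We prove that $\xi_x(T)\asymp\xi_{\tilde x}(T)$ by induction on the number of lifts separating the regions of two points of $T$. If there are none, then $T$ consists of vertices of one region, and we use $x|_{S'}\asymp\tilde x|_{S'}$.

Otherwise, by equivariance we may assume that the axis of $\delta$ is such a lift. By admissibility, its endpoints are not in $T$. It splits $T$ into nonempty sets $T_a$ and $T_b$, on the sides of $a$ and $b$. Put
\[
Q_a=\{\delta^{-j}a,\ \delta^ja,\ \delta^{j+1}a\},\qquad Q_b=\{\delta^{-j}b,\ \delta^jb,\ \delta^{j+1}b\}.
\]
As $j\to\infty$, these points, and the lifts ending at them, converge to $\delta^\pm$. So for large $j$, the set $T_a$ lies between $\delta^{-j}a$ and $\delta^ja$, and $T_a\cup Q_a$ is admissible. Every lift that separates the regions of $T_a\cup Q_a$ also separates those of $T$, and the axis of $\delta$ is no longer among them. By induction, $x$ and $\tilde x$ have the same tropical point on $T_a\cup Q_a$. The same holds on $T_b\cup Q_b$. It holds on $Q_a\cup Q_b$ because $x_A\asymp\tilde x_A$.

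Apply Lemma~\ref{overlap} to the diagonal $(\delta^{-j}a,\delta^ja)$ and the vertex $\delta^{j+1}a$. This gives agreement on $T_a\cup Q_a\cup Q_b$. Apply it again to $(\delta^{-j}b,\delta^jb)$ and $\delta^{j+1}b$. This gives agreement on $T\cup Q_a\cup Q_b$, and hence on $T$.
\end{proof}

We can now prove Le's second conjecture, which completes Theorem~\ref{main}(2).

\begin{cor}\label{conj2}
Let $\bA=\Z,\Q$ or $\R$. Restriction maps the laminations on $S$ with coefficients in $\bA$ onto the points of $\X_{G,S'}(\bA^t)$ for which $\ell=[h_+]$ is dominant and $[h_-]=-w_0\ell$. The twist identifies each fiber with $H(\bA^t)/W_\ell$.
\end{cor}

\begin{proof}
The image lies in the stated set, and $\kappa$ is injective on fibers by Theorem~\ref{gluing}.

Suppose $x$ has coefficients in $\bA$. Then $\ell\in H(\bA^t)$, and the tropical point of $x_A$ has a representative over $\R((t^\bA))$. For this representative, the pinned frames in Step 3 of Theorem~\ref{annulus} are defined over $\R((t^\bA))$. So the distances in \eqref{twist} lie in $H(\bA^t)$, and so does $\kappa$.

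Conversely, take a tropical point as in the statement and any $\lambda\in H(\bA^t)$. Lift the point so that each coordinate in the chart of Lemma~\ref{monomial} is a positive real constant times a power of $t$. By that lemma, we can choose the constants so that $\alpha_i(h_+)=2t^{-\alpha_i(\ell)}$ and $h_-=w_0(h_+^{-1})$. Glue with $\tau=t^{-\lambda}$. Then $\kappa=W_\ell\lambda$. The resulting representation, and its flags at all vertices of regions, are defined over $\R((t^\bA))$. By the reduction to admissible sets, the lamination has coefficients in $\bA$.
\end{proof}

\subsection{Coordinates}\label{coordinates}

Let $S$ be closed, and put $D=-\chi(S)\dim G$. The valuations of the coordinates \eqref{FN} do not classify laminations. We correct them using the positive atlas of the annulus.

\begin{theorem}\label{chart}
There is a semialgebraic homeomorphism $\Phi:\X_{G,S}(\R_{>0})\to\R_{>0}^D$ such that two points of $\X_{G,S}(\cK_{>0})$ are equivalent if and only if $[\Phi(x)]=[\Phi(\tilde x)]$. In particular, $[\Phi]$ identifies the set of laminations with $\R^D$, compatibly with scaling.
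\end{theorem}

\begin{proof}
The space $\X_{G,S'}$ has dimension $D$. By Lemma~\ref{monomial}, a monomial change of coordinates with rational exponents identifies the positive part of $\X_{G,S'}(\gamma)$ with $\R_{>0}^{D-2r}\times H_{>1}$, the last factor being $h$.

The normalized elements of $U_{>0}$ are parameterized by $U_{>0}/H_{>0}\cong\R_{>0}^{N-r}$, through maps that are subtraction-free in both directions. Since $D\geq2N$, we may write $D-2r=(D-2N)+2(N-r)$. Thus \eqref{FN} becomes
\[
x\longmapsto(s,v,v',h,\tau),
\]
where $s\in\R_{>0}^{D-2N}$ and $v,v'\in U_{>0}$ are normalized. The elements $v$ and $v'$ only package coordinates, and need not be related to $u$ and $u'$.

Define $\Phi(x)$ to consist of $s$ and the $2N$ positive coordinates of the point of $\X_{G,A}$ with data $(v,v',h,\tau)$. By \eqref{annulusdata}, $\Phi$ is a semialgebraic homeomorphism onto $\R^D_{>0}$.

By Theorem~\ref{annulus}, $[\Phi(x)]=[\Phi(\tilde x)]$ if and only if
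\[
(s,v,v',h)\asymp(\tilde s,\tilde v,\tilde v',\tilde h)\quad\text{and}\quad\kappa(h,\tau)=\kappa(\tilde h,\tilde\tau).
\]
The first condition says that $x|_{S'}\asymp\tilde x|_{S'}$. Since the twist depends only on $(h,\tau)$, the second says that $\kappa(x)=\kappa(\tilde x)$. Now apply Theorem~\ref{gluing}.
\end{proof}

\section{Compactification of the Hitchin component}

To return from $\cK$ to $\R$ we use the following fact: the image under $[\,\cdot\,]$ of a semialgebraic subset of $\cK_{>0}^j$ is a finite union of closed polyhedra with rational normal vectors \cite{A,AGS}.

\begin{lemma}\label{bounded}
Let $f:\R_{>0}^D\to\R_{>0}$ be semialgebraic. Suppose there is a function $f^t:\R^D\to\R$ with $[f(z)]=f^t([z])$ for all $z\in\cK_{>0}^D$. Then $f^t$ is continuous, piecewise-linear and positively homogeneous, and $\log f-f^t\circ\log$ is bounded on $\R_{>0}^D$.
\end{lemma}

\begin{proof}
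The graph of $f^t$ is the image of the graph of $f$, so it is a finite union of closed polyhedra. Hence $f^t$ is continuous and piecewise-linear, with rational slopes. The automorphisms $t\mapsto t^s$ show that it is homogeneous.

Such a function is a difference of two maxima of rational linear forms. So it is the tropicalization of a ratio $f_0$ of two sums of monomials with rational exponents, and $\log f_0-f^t\circ\log$ is bounded. The semialgebraic functions $f/f_0$ and $f_0/f$ have valuation zero on $\cK_{>0}^D$, so they are bounded there by $t^{-1}$. By the Tarski--Seidenberg principle, they are bounded over $\R$.
\end{proof}

Identify the Hitchin component with $\R^D$ by $\log\Phi$, and add the sphere of rays at infinity. By Theorem~\ref{chart}, this sphere is the set of nonzero laminations modulo scaling. The following theorem completes the proof of Theorem~\ref{main}.

\begin{theorem}\label{ball}
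This closed ball, and the piecewise-linear structure on laminations, do not depend on the choice of $\Phi$. Each mapping class acts piecewise-linearly on laminations, and its action on the Hitchin component is at bounded distance from this map in the coordinates $\log\Phi$. It extends to a homeomorphism of the ball.
\end{theorem}

\begin{proof}
Let $\Phi$ and $\Phi'$ be any two maps with the properties in Theorem~\ref{chart}, and put $\psi=\Phi'\circ\Phi^{-1}$. Lemma~\ref{bounded} applies to the components of $\psi$ and of $\psi^{-1}$. So the change of coordinates $\psi^t$ on laminations is a homogeneous piecewise-linear homeomorphism of $\R^D$. Moreover, $\log\circ\,\psi\circ\exp$ is a homeomorphism at bounded distance from $\psi^t$. It therefore extends to a homeomorphism of the radial compactification, which acts on rays by $\psi^t$.

A mapping class $\varphi$ acts semialgebraically and permutes the one-sided sets. So we may take $\Phi'=\Phi\circ\varphi$.
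\end{proof}

Lemma~\ref{bounded} also applies to every coordinate of a one-sided configuration. Thus a boundary point records the relative growth rates of all these coordinates.

\section{Comparison with other works}

Le proposed to call two points equivalent when they give the same lamination on every cut surface \cite[\S6.3]{Le}. This agrees with Definition~\ref{def}, and two cuts are enough.

\begin{prop}\label{twocuts}
Let $S$ be closed, and let $\gamma,\gamma'$ be disjoint simple closed geodesics. Two points are equivalent if and only if they have the same tropical points on $S\setminus\gamma$ and on $S\setminus\gamma'$.
\end{prop}

\begin{proof}
Necessity is Corollary~\ref{conj1}. For sufficiency, note that each component of $S\setminus(\gamma\cup\gamma')$ has nonabelian fundamental group. So we can choose $a$ and $b$ on lifts of $\gamma$ that no lift of $\gamma'$ separates from the axis of $\delta$. The finite sets defining $x_A$ are then one-sided sets for the surface $S\setminus\gamma'$. Corollary~\ref{conj1} for that surface gives $x_A\asymp\tilde x_A$. Now apply Theorems~\ref{annulus} and~\ref{gluing}.
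\end{proof}

Parreau \cite{P1} compactifies the space of representations by projectivizing the Jordan projections of all the $\rho(\delta)$. We use her result that a sequence along which each Jordan projection stays bounded is relatively compact.

\begin{prop}
Let $S$ be closed. The identity of the Hitchin component extends to a continuous surjection from the ball of Theorem~\ref{ball} onto Parreau's compactification. For $G=PGL_2$ it is a homeomorphism, so the ball is Thurston's. If $w_0\neq-1$ it is not injective.
\end{prop}

\begin{proof}
Let $\delta\ne1$, with $\rho(\delta)$ conjugate to $h\in H_{>1}$. Let $c$ be an endpoint of another axis, both of whose ends lie in a short arc disjoint from its translates under $\delta$. Then $\{c,\delta c,\delta^2c,\delta^+\}$ is one-sided, and its configuration is given by a tuple $(u,huh^{-1})$. So the lamination determines $[h]$.

By Lemma~\ref{bounded}, the Jordan projection $\log h$ is at bounded distance from a continuous homogeneous function $\ell_\delta$ of $\log\Phi$. If all the $\ell_\delta$ vanished on some ray, every Jordan projection would be bounded along that ray, which is impossible. So the map extends continuously. It is onto by compactness.

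For $PGL_2$, the tropical points on a cut surface are measured laminations \cite[\S12]{FG}. With the framings fixed to be attracting, they are determined by the lengths of closed curves. Injectivity follows from Proposition~\ref{twocuts}.

Finally, suppose $w_0\ne-1$, and choose a dominant $\lambda$ different from $\lambda^*=-w_0\lambda$. Take a real Hitchin point and a separating curve $\gamma$, and multiply $\tau$ by $t^{-\lambda}$ or by $t^{-\lambda^*}$. The two laminations have $\ell=0$ and twists $\lambda$ and $\lambda^*$. These twists are distinct and have the same norm, so the laminations are not proportional.

If $\delta$ crosses $\gamma$ exactly $2j>0$ times, then in both cases $\rho(\delta)$ is conjugate to a product
\[
g_1t^{-\lambda_1}\cdots g_{2j}t^{-\lambda_{2j}}.
\]
Here the $\lambda_q$ lie alternately in $W\lambda$ and $W\lambda^*$. The $g_q$ relate frames of disjoint chords, so they are real and totally positive, as in the proof of Theorem~\ref{disc}. Taking traces in the $V_i$ and using (P1) gives $\ell_\delta=j(\lambda+\lambda^*)$ for both laminations. If $\delta$ does not cross $\gamma$, both lengths are zero.
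\end{proof}

In general, then, laminations carry more information than length spectra. Corollary~\ref{conj2} says that the length and twist along a curve together form a point of $(\fa\times\fa)/W$. For $PGL_2$ this is the plane $\R^2/\pm1$ of Dehn--Thurston coordinates. Schrader and Shapiro \cite{SS} use the open Toda system to describe the neighborhood of a curve in type $A$, and Theorem~\ref{annulus} plays a similar role here. We have not compared our integral laminations for $PGL_3$ with the webs of \cite{SW}.

\end{document}
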